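\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\F{{\mathbf F}}
\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\O{{\mathcal O}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\AA{{\mathcal A}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\XX{{\mathfrak X}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\GSp{\mathrm{GSp}}
\def\Sp{\mathrm{Sp}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\Fil{\mathrm{Fil}}
\def\ord{\mathrm{ord}}
\def\gsp{\mathfrak{gsp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\title{Hyperelliptic jacobians and branch points modulo $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
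\maketitle

\section{Introduction}

Let $C_f:y^2=f(x)$ be a hyperelliptic curve of genus $g$ in characteristic $0$, with jacobian $J(C_f)$. Zarhin showed that $\End(J(C_f))=\Z$ if $\deg f\ge5$ and $\Gal(f)$ is the symmetric or alternating group \cite{Z1}. He extended this to other doubly transitive groups, among them $\PSL_m(\F_q)$ with $m>2$ and $q$ odd \cite{Z2}. These theorems rest on the Galois action on the group $J(C_f)_2$ of points of order $2$. That action gives no information when $f$ splits, and it leaves the question open already for $\PSL_2(\F_q)$ with $q$ odd \cite{EZ}.

In this paper we compute a second structure on $J(C_f)_2$, which does not depend on the ground field. At a place above $2$, the Hodge--Tate filtration reduces to a $g$-dimensional subspace of $J(C_f)_2\otimes\bar\F_2$. We prove that, for {\sl every} hyperelliptic curve, this subspace is given by a self-dual Reed--Solomon code built from the branch points. Every endomorphism must preserve this code.

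We deduce that $\End(J(C_f))=\Z$ for every primitive Galois group when $f$ has a single double root modulo $2$. We also obtain explicit congruence conditions that force $\End(J(C_f))=\Z$ and an open Galois image, whatever $\Gal(f)$ is. Finally, we prove a $2$-adic Torelli theorem: if $g\ge3$ and $f$ avoids a certain hypersurface modulo $2$, then the action of a single inertia group on the rational $2$-adic Tate module determines $C_f$ among all hyperelliptic curves. In particular, $J(C_f)$ is isogenous to no other hyperelliptic jacobian.

Naranjo and Pirola \cite{NP} proved the last statement for very general complex curves, that is, outside a countable union of subvarieties; this does not reach curves over $\bar\Q$. For $p$-adic density statements about fibers without extra endomorphisms or with large monodromy, see \cite{MP}, \cite{Fu}. The reduction of hyperelliptic curves at $2$ is studied in \cite{Ray}, \cite{LM}, \cite{FY}, \cite{GP}. The result closest to our formula is the description of the reduction of $J(C_f)_2$ for a class of ordinary curves in \cite{DM}.

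Our computation uses Coleman's idea of expressing Hodge--Tate periods by logarithmic derivatives \cite{Col}. The proof of the Torelli theorem borrows the constructions behind the uniformization of \cite{RZ}. As in \cite{LV}, it compares a family with the orbits of a Frobenius centralizer. We do not make the hypersurface explicit, and we do not decide which Galois groups force $\End(J(C_f))=\Z$ on their own.

\section{Main results}
\label{mainr}

Let $\C_2$ be the completion of $\bar\Q_2$, let $\O$ be its ring of integers and $k=\bar\F_2$ its residue field. A bar denotes reduction to $k$. In this section $K$ is a subfield of $\bar\Q_2$ and $K_a\subset\bar\Q_2$ is its algebraic closure. Every finitely generated field of characteristic $0$ can be embedded in this way. Homomorphisms of abelian varieties are taken over $K_a$.

Let $f\in K[x]$ be separable of degree $n\in\{2g+1,2g+2\}$, where $g\ge1$. Let $B\subset\P^1(K_a)$ be the set of $2g+2$ branch points of $C_f$. We put $J=J(C_f)$, $T=T_2(J)$ and $V=V_2(J)=T\otimes\Q_2$. There is a standard identification
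$$T/2T=J_2=Q_B:=(\F_2^B)^0/\F_2\cdot1_B,$$
where $(\F_2^B)^0$ consists of the functions with sum zero. By \cite{Tate}, \cite{Fon}, $V\otimes\C_2$ is the direct sum of two $g$-dimensional subspaces of Hodge--Tate weights $1$ and $0$. Let $\Lambda\cong\C_2(1)^g$ be the first one. It is isotropic for the Weil pairing. Its {\sl reduction} is the image of $\Lambda\cap(T\otimes\O)$ in $Q_B\otimes k$.

\begin{defn}
\label{code}
Choose a coordinate in which $\infty\notin B$ and put $F(x)=\prod_{\alpha\in B}(x-\alpha)$. Consider the $(g+1)$-dimensional space of vectors
\begin{equation}
\label{RS}
\Bigl(p(\alpha)\big/\sqrt{F'(\alpha)}\Bigr)_{\alpha\in B},\qquad p\in\C_2[x],\quad\deg p\le g.
\end{equation}
The {\sl code} $\CC_B\subset k^B$ is the reduction of its intersection with $\O^B$.
\end{defn}

The signs of the square roots do not affect $\CC_B$. We will see that $1_B\in\CC_B\subset(k^B)^0$, and we put $W_B=\CC_B/k\cdot1_B\subset Q_B\otimes k$. If the points of $B$ are integral and have distinct reductions, then $\CC_B$ is given by formula \eqref{RS} over $k$. In this case it is a generalized Reed--Solomon code.

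\begin{thm}
\label{period}
The reduction of $\Lambda$ is $W_B$.
\end{thm}

In particular, $W_B$ does not depend on the coordinate. Since $\Lambda$ is functorial and $\End(J)/2$ acts faithfully on $J_2$, we obtain the following.

\begin{cor}
\label{hom}
A homomorphism between hyperelliptic jacobians with branch sets $B$ and $B'$ maps $W_B$ into $W_{B'}$. If $0$ and $1$ are the only $\F_2$-linear endomorphisms of $Q_B$ that preserve $W_B$, then $\End(J)=\Z$.
\end{cor}

\begin{thm}
\label{prim}
Suppose $n\ge5$, $f\in\O[x]$ is monic, and $\bar f$ has one double root and $n-2$ simple roots. If $\Gal(f)$ is a primitive permutation group, then $\End(J)=\Z$.
\end{thm}

At an odd prime a double root produces toric reduction, which is the basis of the method of \cite{Hall}. At $2$ the reduction may be potentially good.

\begin{thm}
\label{degrees}
Suppose $f\in\O[x]$ is monic of degree $2g+2$ and $\bar f$ has distinct roots $a_0,\dots,a_{2g+1}$. Assume that $a_0$ has degree at least $3$ over $\F_2(a_1,\dots,a_{2g+1})$.
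\begin{enumerate}
\item[(i)] We have $\End(J)=\Z$.
\item[(ii)] Assume in addition that $K$ is a number field and that the elements $1/(a_i+a_j)$, $1\le i<j\le2g+1$, are linearly independent over $\F_2$. Then the image of $\Gal(K)$ is open in $\GSp(T)$.
\end{enumerate}
Both assumptions on the $a_i$ hold, after renumbering, if their degrees over $\F_2$ are greater than $1$ and pairwise coprime.
\end{thm}

\begin{thm}
\label{torelli}
For all $n\ge3$ and $e\ge1$ there is a nonzero polynomial $\Delta$ over $\F_2$, in the coefficients of a monic polynomial of degree $n$, with the following property. Let $K/\Q_2$ be a finite extension of ramification index at most $e$, and let $f\in\O_K[x]$ be monic of degree $n$ with $\Delta(\bar f)\ne0$. Then $f$ is separable, and:
\begin{enumerate}
\item[(i)] The image of the inertia group is open in $\GSp(T)$.
\item[(ii)] Suppose $g\ge3$. Let $C'$ be a hyperelliptic curve over a finite extension of $K$ such that $V_2(J(C'))\cong V$ as representations of some open subgroup of the inertia group. Then $C'\cong C_f$ over $\bar\Q_2$.
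\end{enumerate}
\end{thm}

\begin{cor}
\label{global}
Let $K$ be a number field and $\mathfrak p$ a prime above $2$ of ramification index at most $e$. Let $f\in K[x]$ be monic and $\mathfrak p$-integral of degree $n\ge7$, with $\Delta(f\bmod\mathfrak p)\ne0$. Then $\End(J)=\Z$, the image of $\Gal(K)$ is open in $\GSp(T)$, and $C_f$ is the only hyperelliptic curve over $K_a$ whose jacobian is isogenous to $J$.
\end{cor}

\begin{rem}
Over a number field, openness in $\GSp(T)$ implies the Mumford--Tate conjecture for $J$ at every prime \cite{LP}. It also implies the Hodge and Tate conjectures for all powers of $J$, since the invariants of the symplectic group are generated by divisor classes.
\end{rem}

\begin{rem}
The condition $\Delta(\bar f)\ne0$ holds for a proportion $1-O_{n,e}(1/q)$ of the residue classes, where $q$ is the order of the residue field. We do not assert that it can be met when $q=2$.
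\end{rem}

Theorem \ref{period} is proved in \S\ref{HT}, Theorems \ref{prim} and \ref{degrees} in \S\ref{endo}, and Theorem \ref{torelli} in \S\S\ref{inertia}--\ref{final}.

\section{Permutation modules and codes}
\label{codes}

From now on $L$ is a complete discretely valued field of characteristic $0$ whose residue field $k$ is algebraically closed of characteristic $2$. We write $\Omega$ for the completion of its algebraic closure $L_a$, and $\O$ for the ring of integers of $\Omega$. The definitions of \S\ref{mainr} make sense with $\Omega$ in place of $\C_2$. For the main results one takes $L$ to be the completed maximal unramified extension of a $2$-adic field; other residue fields are needed only in Lemma \ref{uniform}.

Let $B\subset L_a$ be a finite set of even cardinality and $F=\prod_{\alpha\in B}(x-\alpha)$. For $c\in\O^B$ put
$$\eta_c=\sum_{\alpha\in B}c_\alpha\frac{dx}{x-\alpha},\qquad\eta=\eta_{1_B}=\frac{dF}F.$$
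A {\sl disc} is a set $D=\{|x-b|\le|r|\}$ with $b,r\in L_a$ and $r\ne0$. It has the coordinate $t=(x-b)/r$. We write $\|\varphi(t)dt\|_D$ for the Gauss norm of a rational function $\varphi(t)$. Logarithmic derivatives have norm at most $1$. The reduction of $\eta_c$ on $D$ is
$$\eta_{c,D}=\sum_{\alpha\in B\cap D}\bar c_\alpha\frac{dt}{t-\overline{t(\alpha)}}.$$
This formula also makes sense for $c\in k^B$. We put $\eta_D=\eta_{1_B,D}$.

\begin{defn}
A vector $c\in\O^B$ is {\sl admissible} if $\|\eta_c\|_D^2\le\|\eta\|_D$ for every disc $D$ with $\|\eta\|_D>|2|$.
\end{defn}

\begin{prop}
\label{adm}
The reductions of admissible vectors are exactly the elements of $\CC_B$. Moreover, $\CC_B$ is self-dual and $1_B\in\CC_B\subset(k^B)^0$.
\end{prop}

\begin{proof}
{\bf Step 1.} Let $c\in\O^B$ be of the form \eqref{RS}. Then $p^2/F=\sum c_\alpha^2/(x-\alpha)$. Differentiating, we get
$$\sum_\alpha c_\alpha^2\Bigl(\frac{dx}{x-\alpha}\Bigr)^2=\frac{p^2dx}F\cdot\Bigl(\eta-2\frac{dp}p\Bigr).$$
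The first factor on the right has norm at most $1$. The left side differs from $\eta_c^2$ by terms of norm at most $|2|$. Hence $\|\eta_c\|_D^2\le\max(\|\eta\|_D,|2|)$, and $c$ is admissible.

{\bf Step 2.} Let $\DD(B)\subset k^B$ be the subspace of all $c$ such that
\begin{equation}
\label{ord}
2\,\ord_\xi(\eta_{c,D})+1\ge\ord_\xi(\eta_D)
\end{equation}
for all discs $D$ with $\eta_D\ne0$ and all $\xi\in\P^1(k)$. We claim that admissible vectors reduce into $\DD(B)$.

Let $\vartheta\in|L_a^*|$ be slightly less than $1$. Let $D'$ be a disc of radius $\vartheta|r|$ around a fixed point of the residue class $\xi$; if $\xi=\infty$, let $D'\supset D$ have radius $|r|/\vartheta$. A rational differential with $\|\omega\|_D=1$ satisfies $\|\omega\|_{D'}=\vartheta^{\ord_\xi(\bar\omega)+1}$. So $\|\eta\|_{D'}>|2|$, and admissibility at $D'$ gives \eqref{ord}.

{\bf Step 3.} We prove by induction that $\dim\DD(B)\le\#B/2$. The case $B=\emptyset$ is trivial. Otherwise let $D$ be a disc of least radius containing at least two points of $B$, and put $S=B\cap D$. Then $P=\prod_{\alpha\in S}(t-\overline{t(\alpha)})$ is separable. In characteristic $2$ we have $P'=H^2$ for some $H\ne0$ prime to $P$. Thus $\eta_D=H^2dt/P$. For $c\in\DD(B)$, condition \eqref{ord} at the finite points and at $\infty$ says that
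$$\eta_{c,D}=\frac{HN\,dt}P,\qquad N\in k[t],\quad2\deg N\le\#S-1.$$
The polynomial $N$ determines $c|_S$.

Suppose $\#S=2m$. Then $c|_S$ lies in a space of dimension $m$. Also $\sum_Sc_\alpha=0$, because $\deg HN\le2m-2$. Put $B'=B\setminus S$ and $c'=c|_{B'}$.

Suppose $\#S=2m+1$. Then $\deg H=m$, so those $c|_S$ with $\sum_Sc_\alpha=0$ lie in a space of dimension $m$. Let $B'$ be obtained from $B$ by replacing $S$ with one of its points $\alpha_0$. Let $c'$ agree with $c$ outside $S$, and put $c'_{\alpha_0}=\sum_Sc_\alpha$.

In both cases $c'\in\DD(B')$. Indeed, on a disc not contained in $D$, neither reduced differential changes on passing to $(B',c')$. A disc contained in $D$ has at most one point of $B'$, and then \eqref{ord} is automatic. The kernel of $c\mapsto c'$ has dimension at most $m$, and $\#B'=\#B-2m$. This completes the induction.

Since $\dim\CC_B=\#B/2$, the three steps give $\CC_B=\DD(B)$ and the first assertion. The vector $1_B$ is admissible. Finally, $\sum_\alpha p(\alpha)q(\alpha)/F'(\alpha)=0$ when $\deg pq\le\#B-2$. So $\CC_B$ is self-dual, and in particular orthogonal to $1_B$.
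\end{proof}

\begin{rem}
\label{split}
If the set $S$ in Step 3 has two elements, then comparing dimensions gives $\CC_B=k\cdot1_S\oplus\CC_{B\setminus S}$.
\end{rem}

\begin{rem}
\label{binary}
If the points of $B$ are integral with distinct reductions, then $\CC_B\cap\F_2^B=\{0,1_B\}$. Indeed, a nonzero word of $\CC_B$ has fewer than $\#B/2$ zeros, while for $c\in\F_2^B$ one of $c$ and $c+1_B$ has at least $\#B/2$ zeros.
\end{rem}

\section{Proof of Theorem \ref{period}}
\label{HT}

Enlarging $L$, we may assume that $B\subset L$ and that our curve is $C:y^2=F(x)$. The reduction of $\Lambda$ and $W_B$ both have dimension $g$. So, by Proposition \ref{adm}, the theorem follows from the next statement.

\begin{lem}
Let $c\in\O^B$ represent the image in $Q_B\otimes\O/2$ of an element of $\Lambda\cap(T\otimes\O)$. Then $c$ is admissible.
\end{lem}

\begin{proof}
Let $D$ be a disc of radius $|r|$ with $\varepsilon:=\|\eta\|_D>|2|$. We may assume that $c\ne0$. Choose $a\in D\cap L_a$ such that the open disc $|x-a|<|r|$ contains no zero or pole of $F$, $F'$ or $\eta_c/dx$. Then
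\begin{equation}
\label{value}
\|\eta_c\|_D=\Bigl|r\sum_\alpha\frac{c_\alpha}{a-\alpha}\Bigr|.
\end{equation}
We enlarge $L$ so that it contains $a$, $r$ and the finitely many square roots used below.

{\bf A disc on the curve.} Write $F(a+rX)/F(a)=1+\sum_{j\ge1}b_jX^j$. By the choice of $a$ we have $|b_j|\le1$ and $|jb_j|\le|b_1|=\varepsilon$. Put $s(X)=1+\sum_{j\ge1}\sqrt{b_{2j}}X^j$. Modulo $2$, the difference $F(a+rX)/F(a)-s^2$ is $\sum_{j\text{ odd}}b_jX^j$. Since $\varepsilon>|2|$, it follows that
$$F(a+rX)=F(a)\,s(X)^2\bigl(1+b_1\psi(X)\bigr),$$
where $\psi\in X\O_L[[X]]$ and $\psi'(0)$ is a unit. Put $\beta=\sqrt{b_1}$, and define $X(z)\in z\O_L[[z]]$ by $\psi(X(z))=z^2+2z/\beta$. Then
$$x(z)=a+rX(z),\qquad y(z)=\sqrt{F(a)}\,s(X(z))\,(1+\beta z)$$
satisfy $y^2=F(x)$. The number $\rho=x'(0)$ has absolute value $|2r|/\sqrt\varepsilon$.

{\bf A linear form on $T$.} Every $u\in L_a(C)^*$ becomes a quotient of elements of $\O_{L'}[[z]]$ for some finite $L'/L$. By Weierstrass preparation, $u$ is uniquely the product of a constant, a quotient of distinguished polynomials, and a series $1+\ell(u)z+\cdots$ with integral coefficients. The map
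$$\ell:L_a(C)^*\to\O$$
is a $\Gal(L)$-equivariant homomorphism that kills the constants. We have $\ell(x-\alpha)=\rho/(a-\alpha)$ for $\alpha\in B$.

Let $\tau=(\tau_m)\in T$. Represent $\tau_m$ by a divisor $D_m$ and choose a function $u_m$ with divisor $2^mD_m$. It is unique up to constants and $2^m$th powers, and $u_{m+1}$ agrees with $u_m$ up to the same ambiguity. Hence $\theta(\tau)=\lim\ell(u_m)$ exists and defines a $\Gal(L)$-equivariant $\Z_2$-linear map $\theta:T\to\O$. If $\tau_1$ corresponds to the even subset $S\subset B$, we may take $u_1=\prod_{\alpha\in S}(x-\alpha)$. Therefore
$$\theta(\tau)\equiv\rho\sum_{\alpha\in S}\frac1{a-\alpha}\pmod{2\O}.$$

There is no nonzero equivariant $\Omega$-linear map $\Omega(1)\to\Omega$ \cite{Tate}. So the linear extension of $\theta$ vanishes on $\Lambda$, and $|\rho\sum c_\alpha/(a-\alpha)|\le|2|$. By \eqref{value}, this means that $\|\eta_c\|_D\le\sqrt\varepsilon$.
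\end{proof}

\section{Proof of Theorems \ref{prim} and \ref{degrees}}
\label{endo}

\begin{proof}[Proof of Theorem \ref{prim}]
Let $S$ be the pair of roots with the same reduction. If $n$ is odd, we move $B$ into $\O$ by an element of $\PGL_2(\O)$. By Remarks \ref{split} and \ref{binary}, $W_B\cap Q_B$ is the line spanned by the class of $S$. So $\End(J)/2$ preserves this line. This algebra is normalized by $\Gal(f)$, and therefore it preserves the line spanned by each edge of the graph $\Gal(f)\cdot S$ on the set of roots. By primitivity the graph is connected, so its edges span $Q_B$.

Fix $u\in\End(J)/2$ and color each edge by the eigenvalue of $u$ on it. The edges of a cycle add up to $0$, so those of color $1$ add up to $0$ in $Q_B$. Hence a cycle either is monochromatic or passes through all of $B$ with alternating colors.

A cycle of the second kind has no chord, since a chord would give a shorter cycle with both colors. The graph would then be a cycle of even length, whose bipartition contradicts primitivity. So all cycles are monochromatic. A finite connected vertex-transitive graph has no cut vertex, so any two edges lie on a common cycle. Thus $u$ is a scalar, and $\End(J)=\Z$.
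\end{proof}

Write $W^{(i)}$ for the image of $W_B$ under raising all coordinates to the power $2^i$. Choose a continuous automorphism $\phi$ of $\Omega$ that lifts squaring on $k$. Then $W^{(i)}$ is the reduction of $\Lambda_i=(1\otimes\phi^i)\Lambda$. Call $(i,j)$ a {\sl transversal pair} if $i,j\ge1$ and $W^{(i)}\cap W^{(j)}=0$. For such a pair, the projector $P_{ij}$ onto $\Lambda_i$ along $\Lambda_j$ preserves $T\otimes\O$. It lies in $\gsp(V)\otimes\Omega$, and it reduces to the projector $\bar P_{ij}$ onto $W^{(i)}$ along $W^{(j)}$.

\begin{defn}
A tuple of $2g+2$ distinct elements of $k$ is {\sl full} if every $\F_2$-subspace of $\End(Q_B)$ whose $k$-span contains all the $\bar P_{ij}$ has dimension greater than $2g^2+g$.
\end{defn}

\begin{rem}
\label{open}
Fullness is a Zariski open condition defined over $\F_2$. Indeed, $W^{(i)}$ depends algebraically on the tuple for $i\ge1$, transversality is open, and there are only finitely many subspaces to consider.
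\end{rem}

\begin{lem}
\label{big}
Suppose $B$ reduces to a full tuple.
\begin{enumerate}
\item[(i)] A $\Q_2$-subspace $\mathfrak g\subset\gsp(V)$ whose $\Omega$-span contains all the $P_{ij}$ equals $\gsp(V)$.
\item[(ii)] A connected reductive subgroup $G\subset\GSp(V)$ whose base change to $\Omega$ contains the Hodge--Tate cocharacter equals $\GSp(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
The $k$-span of $(\mathfrak g\cap\End(T))/2$ contains the $\bar P_{ij}$. Since $\dim\gsp(V)=2g^2+g+1$, we get (i).

For (ii), let $\mu_i$ be the conjugate of the Hodge--Tate cocharacter by $\phi^i$. The parabolic subgroups of $G_\Omega$ defined by $\mu_i$ and $\mu_j$ are the stabilizers of $\Lambda_i$ and $\Lambda_j$. They share a maximal torus. Conjugating each cocharacter into this torus within its own parabolic subgroup, we find commuting projectors in $\mathrm{Lie}(G)\otimes\Omega$ with images $\Lambda_i$ and $\Lambda_j$. For a transversal pair the first one must be $P_{ij}$. Now apply (i).
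\end{proof}

\begin{proof}[Proof of Theorem \ref{degrees}]
Put $h=\prod_{i\ge1}(x-a_i)$ and $\F_{2^d}=\F_2(a_1,\dots,a_{2g+1})$. Represent elements of $Q_B\otimes k$ by vectors with $c_0=0$. The formula
$$c_i=r(a_i)/h'(a_i),\qquad1\le i\le2g+1,$$
identifies $Q_B\otimes k$, over $\F_{2^d}$, with the space $M$ of polynomials $r$ of degree less than $2g$. Write $M=\langle1,x\rangle\otimes M^+$, where $M^+=M\cap k[x^2]$, and put $M_t=(x+t)M^+$.

Squaring \eqref{RS}, we see that $W^{(1)}$ consists of the residue vectors of the forms $q\,dx/\bar f$ with $q\in k[x^2]$ of degree at most $2g$. The condition $c_0=0$ means that $(x+a_0)^2$ divides $q$. Hence $W^{(1)}=M_{a_0}$. The spaces $W^{(1+dm)}$ are therefore the $M_t$ with $t$ conjugate to $a_0$ over $\F_{2^d}$. There are at least three of them, and they are pairwise complementary.

(i) Let $u\in\End(Q_B)$ preserve $W_B$. Then it preserves three spaces $M_t$, so it has the form $1\otimes u^+$ and preserves every $M_t$. For $j\ge1$, the space $M_{a_j}$ is the coordinatewise square of the code of the $2g$ points $a_i$ with $i\ne0,j$. By Remark \ref{binary}, it contains exactly one nonzero vector of $Q_B$, namely the class $w_j$ of the pair $\{a_0,a_j\}$. So each $w_j$ is an eigenvector of $u$. The $2g+1$ vectors $w_j$ span $Q_B$ and their only linear relation is $\sum w_j=0$. Hence $u$ is a scalar, and Corollary \ref{hom} applies.

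(ii) The projectors attached to three spaces $M_t$ span $\End\langle1,x\rangle\otimes1$. This algebra contains $d/dx$. By Lagrange interpolation, $d/dx$ acts on vectors as
$$\sum_{1\le i<j}\frac{N_{ij}}{a_i+a_j},\qquad N_{ij}(c)=(c_i+c_j)(e_i+e_j),$$
where the $e_i$ are the coordinate vectors. By the independence assumption, an $\F_2$-subspace whose $k$-span contains $d/dx$ contains every $N_{ij}$.

The $2g^2+g$ operators $N_{ij}$ are linearly independent on $Q_B$. Indeed, a combination vanishing on $Q_B=(\F_2^{2g+1})^0$ also kills the vector $(1,\dots,1)$, so it vanishes on $\F_2^{2g+1}$; and its coefficients are its off-diagonal entries. The $N_{ij}$ are self-adjoint, while a projector $\bar P_{ij}$ has adjoint $1-\bar P_{ij}$. So the tuple is full.

The identity component $G$ of the Zariski closure of the image of $\Gal(K)$ is reductive \cite{Fal} and contains the Hodge--Tate cocharacter \cite{Sen}. The image contains an open subgroup of $G(\Q_2)$ \cite{Bog}. Now (ii) follows from Lemma \ref{big}.

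Finally, suppose the degrees of the $a_i$ are greater than $1$ and pairwise coprime. We may number them so that $a_0$ has degree at least $3$, which gives the first assumption. Let $\sigma_i$ be a power of Frobenius that squares $a_i$ and fixes the other $a_j$. The operator $(\sigma_i-1)(\sigma_j-1)$ kills all of our fractions except $1/s$, where $s=a_i+a_j$. It sends $1/s$ to
$$\frac{vw(v+w)}{s(s+v)(s+w)(s+v+w)},\qquad v=a_i^2+a_i,\quad w=a_j^2+a_j.$$
This is nonzero: if $v=w$, then $v=w=1$ and both degrees equal $2$. Linear independence follows.
\end{proof}

\section{Inertia groups and lattices}
\label{inertia}

For a monic $F\in k[x]$ of degree $2g+2$ write $F'=H^2$. Consider the condition that $F$ is separable and $H$ is separable of degree $g$. It is open. It is nonempty, as one sees from $F=A^2+xH^2$ with $A$ monic of degree $g+1$ and prime to $H$. Fullness is also open and nonempty, by Remark \ref{open} and the preceding proof. We fix a nonzero polynomial $\Delta_0$ over $\F_2$ in the $2g+2$ roots whose nonvanishing implies both conditions.

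In this section $C$ is the curve $y^2=F(x)=\prod_{\alpha\in B}(x-\alpha)$, where $B\subset\O_L$ and $\Delta_0(\bar B)\ne0$. Let $E$ be the supersingular curve $w^2+w=t^3$ over $k$, and let $A_0=E^g$ with the product polarization. The next lemma is a known type of computation (see \cite{Ray}, \cite{LM}).

\begin{lem}
\label{ss}
The principally polarized variety $J$ has potentially good reduction, with special fiber $A_0$.
\end{lem}

\begin{proof}
The polynomial $F'^2-2FF''$ reduces to $H^4$, so each zero of $H$ lifts to a root $\xi\in\O$ of it. Then
$$F(\xi+X)=(s_0+s_1X)^2+b_3X^3+b_4X^4+\cdots$$
with integral coefficients. Here $s_0$ and $b_3$ are units, because $\bar F$ and $H$ are separable. Substituting $X=4^{1/3}t$ and $y=s_0+s_1X+2w$, we obtain an equation that reduces to $w^2+\bar s_0w=\bar b_3t^3$. So the stable reduction of $C$ has $g$ components isomorphic to $E$. They account for the whole genus.
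\end{proof}

\begin{prop}
\label{localopen}
The image of $\Gal(L)$ is open in $\GSp(T)$.
\end{prop}

\begin{proof}
We may assume that $J$ has good reduction. All slopes of its isocrystal are $1/2$. By weak admissibility, every subrepresentation $U\subset V$ satisfies $\dim(U_\Omega\cap\Lambda)=\frac12\dim U$. The same then holds for each $\Lambda_i$, so every $P_{ij}$ preserves $U_\Omega$. By Lemma \ref{big}(i), $U$ is stable under $\gsp(V)$. Thus $V$ is irreducible, and the identity component $G$ of the Zariski closure of the image is reductive. By Sen's theorem \cite{Sen}, $G$ contains the Hodge--Tate cocharacter and the image contains an open subgroup of $G(\Q_2)$. It remains to apply Lemma \ref{big}(ii).
\end{proof}

Put $\Gamma(2^c)=\{\gamma\in\GSp(T)\mid\gamma\equiv1\bmod2^c\}$.

\begin{lem}
\label{uniform}
There is an integer $c=c(g,e)$ such that the image of $\Gal(L)$ contains $\Gamma(2^c)$ whenever $L$ has absolute ramification index at most $e$.
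\end{lem}

\begin{proof}
Otherwise there are pairs $(L_m,B_m)$ for which the image does not contain $\Gamma(2^m)$. Let $\O^*$ be a nonprincipal ultraproduct of the $\O_{L_m}$, and $L^*$ its fraction field. The ring $\O^*/\bigcap_i2^i\O^*$ is a complete discrete valuation ring with algebraically closed residue field. Its fraction field $L$ is the residue field of the henselian valuation ring $\O^*[1/2]$.

The $B_m$ define a smooth curve over $\O^*[1/2]$, whose fiber over $L$ again satisfies $\Delta_0\ne0$. By Proposition \ref{localopen}, the image of $\Gal(L)$ contains $\Gamma(2^c)$ for some $c\ge2$. The Galois images modulo $2^{c+1}$ over $L$ and over $L^*$ coincide by the henselian property. By \L o\'s's theorem they coincide with the image over $L_m$ for infinitely many $m$. But a closed subgroup whose image modulo $2^{c+1}$ contains $\Gamma(2^c)/\Gamma(2^{c+1})$ contains $\Gamma(2^c)$, as one sees by repeated squaring. This is a contradiction.
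\end{proof}

\begin{lem}
\label{lattice}
Suppose $g\ge3$ and $L$ has absolute ramification index at most $e$. Let $J'$ be the jacobian of a hyperelliptic curve over a finite extension of $L$. Let $V_2(J')\cong V$ be an isomorphism commuting with an open subgroup of $\Gal(L)$, and let $T'\subset V$ be the image of $T_2(J')$. Then, after scaling, $T\subset T'\subset2^{-N}T$, where $N$ depends only on $g$ and $e$.
\end{lem}

\begin{proof}
Adjoining the points of order $3$ multiplies $e$ by a bounded factor, so we may assume that $J$ has good reduction. Take $c$ as in Lemma \ref{uniform}. By Proposition \ref{localopen}, the two Weil pairings on $V$ are proportional.

Let $L_1$ be the fixed field of the stabilizer of $T'$ in $\Gal(L)$. Then $T'$ is the Tate module of a $2$-divisible group $\GG'$ over $\O_{L_1}$ isogenous to that of $J$. Over a finite extension of $L_1$, the variety $J'$ has good reduction \cite[IX, 5.10]{SGA}, and its $2$-divisible group is $\GG'$ by Tate's theorem \cite{Tate}. By the same theorem its polarization on $\GG'$ is defined over $\O_{L_1}$. The residue field does not change, so the Serre--Tate theorem \cite{Katz} gives a model over $L_1$ of the polarized variety $J'$, with Tate module $T'$. By the precise form of Torelli's theorem \cite{Serre}, this model is the jacobian of a hyperelliptic curve over $L_1$. Hence the image of $\Gal(L_1)$ in $\mathrm{Aut}(T'/2T')$ embeds in the symmetric group $\mathbf S_{2g+2}$.

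There is a symplectic basis $e_i,f_i$ of $T$ such that $T'$ has the basis
$$e_i'=2^{m/2+b_i}e_i,\qquad f_i'=2^{m/2-b_i}f_i,\qquad b_1\ge\dots\ge b_g\ge0.$$
Put $d_r=b_r-b_{r+1}$ for $r<g$, and $d_g=2b_g$. It suffices to show that all $d_r<c$.

Suppose $d_r\ge c$. Let $U_r\subset\Sp(T')$ be the unipotent radical of the stabilizer of $\langle e_1',\dots,e_r'\rangle$. Writing its elements in the basis of $T$, we see that $U_r(\Z_2)\subset\Gamma(2^c)$. Therefore $U_r(\F_2)$ embeds in $\mathbf S_{2g+2}$. But $U_r(\F_2)$ contains an elementary abelian $2$-group of rank at least $2g-1$: take $U_1(\F_2)$ itself if $r=1$, and $(U_r\cap U_g)(\F_2)$ if $r\ge2$. Elementary abelian $2$-subgroups of $\mathbf S_{2g+2}$ have rank at most $g+1$, and $g+1<2g-1$.
\end{proof}

\section{Proof of Theorem \ref{torelli}}
\label{final}

We need two more lemmas. The first is a Torelli statement for families, in the spirit of Griffiths's infinitesimal method.

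\begin{lem}
\label{germ}
Let $g\ge3$. Let $y^2=F$ and $y^2=\tilde F$ be smooth families of hyperelliptic curves of genus $g$ over $R=\Omega[[t_1,\dots,t_m]]$. Suppose the Kodaira--Spencer map of the first has rank $2g-1$ at the origin. If their first de Rham cohomology modules are isomorphic, compatibly with the connections, Hodge filtrations and cup products, then their closed fibers are isomorphic.
\end{lem}

\begin{proof}
Identify $\Fil^1$ with the polynomials $p$ of degree less than $g$ by $p\mapsto p\,dx/y$. For a tangent vector $v$ we have $\nabla_v(p\,dx/y)=-\frac12p\,v(F)\,dx/y^3$ when $p$ has constant coefficients. If $\deg F=2g+2$, a residue computation gives
$$\kappa_v(p,q):=\langle\nabla_vp,q\rangle=c_0\sum_{F(\alpha)=0}\frac{v(F)(\alpha)\,p(\alpha)q(\alpha)}{F'(\alpha)^2}$$
with a universal constant $c_0\ne0$. The map $v(F)\mapsto\kappa_v$ takes the polynomials of degree at most $2g+2$ onto the $(2g-1)$-dimensional space of linear forms in the product $pq$. Its kernel is the $4$-dimensional space of trivial deformations
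$$aF'+bF,\qquad\deg a\le2,\quad b=-(g+1)a'+\mathrm{const}.$$

By the rank assumption, all linear forms in $pq$ occur as $\kappa_v$, for both families. So the given isomorphism respects the kernels of multiplication on $\mathrm{Sym}^2\Fil^1$. These quadrics cut out the rational normal curves. After changing $\tilde F$ by an element of $\GL_2(R)$ and a unit, we may therefore assume that the isomorphism sends $p\,dx/y$ to $p\,dx/y$ for all $p$. A common change of coordinate makes both degrees $2g+2$.

We now work at the origin. Fix $\xi\in\Omega$ and choose $v$ with $\kappa_v(p,q)=-c_0p(\xi)q(\xi)$. By Lagrange interpolation,
$$v(F)=\frac{F(\xi)F'-F'(\xi)F}{x-\xi}+aF'+bF$$
with $a,b$ as above. Take $p=(x-\xi)^2$, which is allowed since $g\ge3$. Then $p\,v(F)=A_1F'+A_2F$, where
$$A_1=F(\xi)(x-\xi)+ap,\qquad A_2=-F'(\xi)(x-\xi)+bp.$$
Subtracting the exact form $d(A_1/y)$, we find that $\nabla_vp=-(A_1'+A_2/2)$. This is a polynomial of degree less than $g$, and its value at $\xi$ is $-F(\xi)$. The same $v$ and the same computation in the second family give $-\tilde F(\xi)$. Hence $F=\tilde F$ at the origin.
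\end{proof}

From now on $k=\bar\F_2$, and $\breve\Z_2$ is its ring of Witt vectors. Let $R$ be the $2$-adic completion of $\breve\Z_2[\alpha_0,\dots,\alpha_{2g+1}]$ localized at a lift of $\Delta_0$. Let $X$ be the affinoid of $R[1/2]$, and $\mathbf B$ the closed unit polydisc of some dimension $d$.

\begin{lem}
\label{finite}
Let $Z\subset\mathbf B\times X$ be a closed analytic subset. There is a nonzero $\delta\in R/2R$ such that, for every $a\in\Z_2^d$, either $Z_a=X$ or $\delta$ vanishes on the reduction of every point of $Z_a$.
\end{lem}

\begin{proof}
The set $Z$ is defined by finitely many elements of $R\langle a\rangle$, and it suffices to treat a single one, $\theta$. Lift an $\F_2$-basis of $R/2R$ to elements $r_i\in R$. Then $\theta=\sum\theta_ir_i$, where $\theta_i\in\Z_2\langle a\rangle$ tends to $0$. Let $\mathfrak a$ be the ideal generated by the $\theta_i$. By the Artin--Rees lemma, $\theta_i\in2\mathfrak a$ for all $i$ outside a finite set $\Sigma$.

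If $a\in\Z_2^d$ and $\theta(a)\ne0$, write $\theta(a)=2^mu$ with $u\in R\setminus2R$. Then $\bar u$ lies in the $\F_2$-span of the $\bar r_i$ with $i\in\Sigma$. This span is finite and $R/2R$ is a domain. So we may take for $\delta$ the product of its nonzero elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
It suffices to treat $n=2g+2$ and to find $\Delta$ as a polynomial over $k$ in the roots. Indeed, the product of its conjugates under Frobenius and under permutations is a polynomial over $\F_2$ in the coefficients. For odd $n$, the $\PGL_2(k)$-translates of $\{\Delta\ne0\}$ form an open set that contains tuples with one entry $\infty$, and elements of $\PGL_2(k)$ lift to $\breve\Z_2$.

We take $\Delta$ divisible by $\Delta_0$. Then the roots lie in the completed maximal unramified extension $L$ of $K$, and (i) is Proposition \ref{localopen}. Let us prove (ii). Take $N$ as in Lemma \ref{lattice}, and let $\mathsf A$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with level $3$ structure.

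{\bf Step 1. Finitely many families.} Let $X_1$ be a connected component of the finite \'etale cover of $X$ that parametrizes level $3\cdot2^N$ structures on $J$. By Lemma \ref{ss}, $J$ extends to an abelian scheme over a quasi-compact flat formal model $\XX$ of $X_1$ \cite{BL}. The reduced special fiber of $\XX$ is connected and has finite image in $\mathsf A$. So the family is constant on it, equal to $A_0$.

Fix a lattice $T\subset T'\subset2^{-N}T$ that is self-dual up to a scalar. After a blow-up of $\XX$, the closure of the subgroup $T'/T$ is flat \cite{BL}. The quotient is a principally polarized abelian scheme $\AA$ over $\XX$. Let $\GG$ be its $2$-divisible group. By rigidity of quasi-isogenies \cite{Katz}, over $\XX/4$ there is a quasi-isogeny $\rho:A_0\to\AA$ that is an isomorphism away from $2$ and respects the polarizations up to a power of $2$. There are finitely many pairs $(X_1,T')$.

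{\bf Step 2. Twists.} Let $I$ be the $\Q$-group of self-quasi-isogenies of $A_0$ that respect the polarization up to a scalar. Let $I^1$ be the subgroup respecting it exactly. This is the unitary group of a definite hermitian form over the quaternion algebra ramified at $2$ and $\infty$.

For $j\in I(\Q_2)$ we define $\AA_j$ as follows. Over $\XX/4$, divide $A_0$ by the kernel of the isogeny $2^m\rho j:A_0[2^\infty]\to\GG$, with $m$ large. The quotient has $2$-divisible group $\GG$, so it lifts to $\XX$ by the Serre--Tate theorem. A $2$-power multiple of the polarization of $A_0$ induces a principal polarization on it, which lifts because on $\GG$ it is a unit multiple of that of $\AA$. With the level structure coming from $A_0$, we get a morphism $\psi_j:X_1\to\mathsf A^{\mathrm{an}}$.

Let $C'$ be as in (ii), and $J'=J(C')$. We claim that $J'$ is a fiber of some $\AA_j$, at a point $x\in X_1$ above the roots of $f$. By Lemma \ref{lattice} and its proof, $J'$ has potentially good reduction and its $2$-divisible group is $\GG_x$ for one of the pairs $(X_1,T')$, with proportional polarizations. In particular its special fiber $J'_k$ is supersingular. Definite quaternion hermitian forms of equal rank are isometric, so there is a polarized quasi-isogeny $\rho':A_0\to J'_k$. The group $I^1$ is simply connected and $I^1(\Q_2)$ is not compact. By strong approximation \cite{PR}, we can choose $\rho'$ to be an isomorphism away from $2$. Then $j=\rho^{-1}\rho'$, computed on $2$-divisible groups, has the required property by the Serre--Tate theorem.

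The polarized scheme $\AA_j$ depends only on the class of $j$ in $I(\Q_2)/I(\Z[1/2])$. This quotient is compact, because $I^1(\mathbf R)$ is compact \cite{PR}. So we may keep $j$ in a fixed compact set.

{\bf Step 3. Analytic dependence on $j$.} Fix $j_0$. Through $\rho j_0$, the Lie algebra of $I(\Q_2)$ acts by quasi-endomorphisms on $\GG$ over $\XX/4$. Choose a basis $Y_1,\dots,Y_d$ of it such that each $Y_i/8$ is an endomorphism, and put $Y(a)=\sum a_iY_i$. Then $\exp(-Y(a))$ acts on the covariant Dieudonn\'e module of $\GG$ over $\XX\langle a\rangle$. It is a symplectic similitude congruent to $1$ modulo $4$.

The divided powers on the ideal $(4)$ are topologically nilpotent. So, by Grothendieck--Messing theory \cite{Mes}, applying $\exp(-Y(a))$ to the Hodge filtration defines a polarized lift to $\XX\langle a\rangle$ of $\AA_{j_0}\bmod4$. For $a\in\Z_2^d$, the automorphism $\exp Y(a)$ of $\GG\bmod4$ lifts to an isomorphism from the new $2$-divisible group to $\GG$. We thus obtain a morphism
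$$\Psi:\mathbf B\times X_1\to\mathsf A^{\mathrm{an}},\qquad\Psi(a,\cdot)=\psi_{j_0\exp Y(a)}\quad(a\in\Z_2^d).$$

Let $\HH$ be the Zariski closure of the locus of hyperelliptic jacobians in the generic fiber of $\mathsf A$. Let $Z\subset\mathbf B\times X$ be the image of $\Psi^{-1}(\HH)$; it is closed because $X_1\to X$ is finite. Lemma \ref{finite} attaches an element $\delta$ to $Z$. Finitely many open sets $j_0\exp Y(\Z_2^d)$ cover our compact set. Let $\Delta$ be the product of $\Delta_0$ and the numerators of all the resulting $\delta$, over all pairs $(X_1,T')$.

{\bf Step 4. Conclusion.} Suppose $\Delta(\bar f)\ne0$, and write $J'=\psi_j(x)$ as in Step 2. Since $\psi_j(x)\in\HH$, the corresponding fiber $Z_a$ is all of $X$. As $X_1$ is irreducible, we get $\psi_j(X_1)\subset\HH$.

The $2$-divisible groups of $\AA_j$ and $J$ are isogenous over $\XX$, with proportional polarizations. So their de Rham cohomology bundles on $X_1$ are isomorphic, compatibly with connections and filtrations, and with cup products up to a constant \cite{MM}. In particular $d\psi_j$ has rank $2g-1=\dim\HH$.

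Hence, on a dense Zariski open subset of $X_1$, the map $\psi_j$ lands in a dense open subset of $\HH$ over which the universal family is, \'etale locally, the jacobian of a hyperelliptic curve. Lemma \ref{germ} shows that $\AA_j$ and $J$ have isomorphic polarized fibers there. The two maps from $X_1$ to the coarse moduli space of principally polarized abelian varieties therefore agree everywhere. So $J'\cong J(C_f)$ as polarized varieties, and $C'\cong C_f$ by Torelli's theorem.
\end{proof}

\begin{ex}
Let $d$ be the order of $2$ modulo $2g+1$, and let $\zeta$ be a root of unity of odd order not dividing $2^{2d}-1$. By Theorem \ref{degrees}(i), the jacobian of
$$y^2=(x^{2g+1}-1)(x-\zeta)$$
has endomorphism ring $\Z$. Next, let $p_0,\dots,p_{2g+1}$ be distinct primes, and let $\zeta_i$ be a root of unity of order $2^{p_i}-1$. By Theorem \ref{degrees}(ii), the jacobian of $y^2=\prod(x-\zeta_i)$ has open Galois image. Both statements remain true if the roots are replaced by any algebraic integers congruent to them modulo one prime above $2$.
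\end{ex}

\begin{ex}
Let $n\ge7$ and let $G$ be any subgroup of $\mathbf S_n$. Choose a number field $K_0$ with an unramified prime $\mathfrak p$ above $2$ of large residue degree. By Hilbert's irreducibility theorem with weak approximation, there is a monic $\mathfrak p$-integral $f\in K_0[x]$ with Galois group $\mathbf S_n$ and $\Delta(f\bmod\mathfrak p)\ne0$, where $e=1$. Its splitting field is unramified at $\mathfrak p$. Over the fixed field $K$ of $G$ we have $\Gal(f)=G$, and all the conclusions of Corollary \ref{global} hold.
\end{ex}

\end{document}
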